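\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wot}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Separately quantum invariant arrays]{Separately quantum invariant arrays, commuting squares and the Jones index}
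\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinite arrays of tracial noncommutative random variables, of any dimension, whose distribution is invariant when a free quantum group acts on each index separately. They are the free developments of cubes of von Neumann algebras which satisfy an analogue of Gromov's flag condition. In dimension two these cubes are the commuting squares. For separately quantum rotatable matrices with independent row and column tails we find all distributions explicitly. The result is a free version of Aldous's singular value expansion, in which the multiplicities range over Jones's set $\{2\cos(\pi/n):n\geq3\}\cup[2,\infty)$ instead of the positive integers.
\end{abstract}

\maketitle

\section{Introduction}

An infinite matrix $(X_{ij})$ of random variables is \textit{separately exchangeable} if its law is unchanged when rows and columns are permuted independently of each other. It is \textit{separately rotatable} if the same holds for orthogonal transformations. Aldous \cite{ald} and Hoover \cite{hoo} showed that the separately exchangeable matrices are those with a representation
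\[
X_{ij}=f(\alpha,\xi_i,\eta_j,\lambda_{ij})
\]
in terms of independent uniform variables. Arrays of dimension $d$ have a similar representation, with one family of variables for each subset of the $d$ indices. An ergodic separately rotatable matrix has the form
\begin{equation}\label{aldous}
X_{ij}=\sqrt\gamma\,G_{ij}+\sum_m\sqrt{\lambda_m}\,U_{im}V_{jm},
\end{equation}
with independent standard Gaussians $G_{ij},U_{im},V_{jm}$; see \cite{ald} and the book \cite{kal}. Its law is thus given by $\gamma$ and a summable list of numbers $\lambda_m$, each occurring with an integer multiplicity.

The free theory of distributional symmetries began with the theorem of K\"ostler and Speicher \cite{ks} that invariance of a sequence under the quantum permutation groups $S_n^+$ is equivalent to being free and identically distributed with amalgamation. It was extended to sequences of algebras \cite{cur1}, to the free orthogonal groups $O_n^+$ \cite{cur2}, and to the free hyperoctahedral and bistochastic groups $H_n^+,B_n^+$ \cite{bcs}. Banica, Curran and Speicher asked in \cite{bcs} whether Aldous's results on arrays have quantum extensions. Curran and Speicher \cite{cs} then characterized the matrices invariant under \textit{conjugation} by $O_n^+$ or $H_n^+$. Their answer, in terms of $R$-cyclicity, does not resemble the classical one, and their method is confined to dimension two. They set separate invariance aside as unlikely to be interesting for free probability, because it admits the products $a_i\otimes b_j$ of two classically independent free sequences.

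We show here that separate invariance has a complete structure theory. It parallels the classical one in every dimension, and it leads directly to subfactors. Throughout, von Neumann algebras carry a faithful normal \textit{tracial} state $\tau$.

Let $[d]=\{1,\dots,d\}$ and $\hat k=[d]\setminus\{k\}$. A \textit{cube} is a von Neumann algebra $D$ with subalgebras $D_I$, $I\subset[d]$, which increase with $I$ and satisfy $D_{[d]}=D$. A \textit{free development} of the cube is an algebra generated by copies $\rho_\bi(D)$, $\bi\in\N^d$. Two copies are glued along $D_I$ when their indices agree on $I$, and in each of the $d$ directions the parallel slices are free with amalgamation over their common part (see Definition \ref{development}). Write $E_K$ for the conditional expectation onto $D_K$, and $[\mc X]$ for the closed linear span of $\mc X$ in $L^2$. We call the cube \textit{flag} if
\begin{equation}\label{flag}
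E_K(D_ID_J)\subset[D_{I\cap K}D_{J\cap K}]\qquad\text{for all } I,J,K.
\end{equation}

\begin{maintheorem}\label{thm1}
A cube has a free development if and only if it is flag. The free development is unique up to isomorphism.
\end{maintheorem}

For $d=1$ this is Voiculescu's amalgamated free product. For $d=2$ the flag cubes are exactly the commuting squares, while for $d\geq3$ it is not enough that the expectations commute. The name comes from group theory. For group algebras, \eqref{flag} becomes $\Gamma_K\cap\Gamma_I\Gamma_J=\Gamma_{I\cap K}\Gamma_{J\cap K}$. This is Tits's criterion for a coset complex to be flag \cite{tits}, which is in turn Gromov's link condition for nonpositive curvature \cite{bh}. Related constructions of operator algebras include Popa's amalgamated free products over commuting squares \cite{pop}, triangles of algebras \cite{bil}, graph products \cite{cf} and Bruhat decompositions \cite{les}.

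Flag cubes take the place of the function $f$ in the Aldous--Hoover theorem. To state this for all four free quantum groups, put
\[
\Lambda(S^+)=\N,\qquad \Lambda(H^+)=2\N,\qquad \Lambda(B^+)=\{1,2\},\qquad \Lambda(O^+)=\{2\}.
\]

\begin{maintheorem}\label{thm2}
Let $G^{(1)},\dots,G^{(d)}\in\{S^+,H^+,B^+,O^+\}$, and let $X=(x_\bi)_{\bi\in\N^d}$ be an array whose entries are families $x_\bi=(x_\bi^a)_a$ of self-adjoint random variables. The following are equivalent:
\begin{enumerate}
\item For each $k$, the array $X$ is $G^{(k)}$-invariant in its $k$-th index.
\item There are a flag cube $(D_I)$ and families $y_I$ of self-adjoint elements, with $D_I=W^*(y_J:J\subset I)$, such that:
\begin{itemize}
\item for each $k$, the $D_{\hat k}$-valued free cumulants of $(y_I)_{I\ni k}$ vanish in all orders outside $\Lambda(G^{(k)})$;
\item for some subfamily $x$ of $y_{[d]}$, the array $X$ has the same distribution as the array $(\rho_\bi(x))_{\bi\in\N^d}$ in the free development.
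\end{itemize}
\end{enumerate}
In particular, the separately $S^+$-invariant arrays are, in distribution, exactly the arrays $(\rho_\bi(x))$, where $x$ is any family of self-adjoint elements in any flag cube.
\end{maintheorem}

So every commuting square gives a separately quantum exchangeable matrix, and there are no others.

For quantum rotations we can go further and find the analogue of \eqref{aldous}. Given a matrix $X=(x_{ij})$, let
\[
\mc R=\bigcap_nW^*(x_{ij}:j>n),\qquad \mc C=\bigcap_nW^*(x_{ij}:i>n).
\]
We say that $X$ has \textit{independent tails} if $\mc R$ and $\mc C$ commute and $\tau(rc)=\tau(r)\tau(c)$ for $r\in\mc R$, $c\in\mc C$. For a classical separately exchangeable matrix this is just ergodicity. It also holds in the example $a_i\otimes b_j$ above.

Let $NC_2(k)$ be the set of noncrossing pairings of $k$ points on a line. Given $\pi,\sigma\in NC_2(k)$, draw $\pi$ by arcs above the line and $\sigma$ by arcs below it. The result is a \textit{meandric system}, a union of closed loops. Orient a loop $\ell$, and let $\ell_+$ and $\ell_-$ be the numbers of its arcs which are traversed to the right and to the left. Let
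\[
\mathbb J=\{2\cos(\pi/n):n\geq3\}\cup[2,\infty)
\]
be the set of square roots of the finite index values of Jones \cite{jon}. Call a finite, compactly supported positive measure $\nu$ on $[0,\infty)^2$ \textit{admissible} if it is symmetric under $(s,t)\mapsto(t,s)$, its restriction to $(0,\infty)^2$ is purely atomic, and each atom in $(0,\infty)^2$ has \textit{multiplicity}
\[
\delta(s,t):=\frac{\nu(\{(s,t)\})}{\sqrt{st}}\in\mathbb J.
\]
There is no further condition on the two axes. For such a measure set
\[
w_\nu(\pi,\sigma)=\prod_{\ell}\int s^{(\ell_+-1)/2}\,t^{(\ell_--1)/2}\,d\nu(s,t),
\]
where $\ell$ runs over the loops and $0^0=1$. By symmetry this does not depend on the orientations.

\begin{maintheorem}\label{thm3}
For a matrix $X=(x_{ij})_{i,j\in\N}$ with self-adjoint entries, the following are equivalent:
\begin{enumerate}
\item $X$ is separately $O^+$-invariant and has independent tails.
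\item There is an admissible measure $\nu$ such that, for all $k$ and all $\bi,\bj\in\N^k$,
\begin{equation}\label{moments}
\tau(x_{i_1j_1}\cdots x_{i_kj_k})=\sum_{\substack{\pi,\sigma\in NC_2(k)\\ \pi\leq\ker\bi,\ \sigma\leq\ker\bj}}w_\nu(\pi,\sigma).
\end{equation}
\end{enumerate}
The measure $\nu$ is determined by the distribution of $X$, and every admissible measure occurs.
\end{maintheorem}

The literal translation of \eqref{aldous} is $x_{ij}=\sqrt\gamma\,c_{ij}+\sum_m\sqrt{\lambda_m}\,a_{im}\otimes b_{jm}$, where $(a_{im})$, $(b_{jm})$, $(c_{ij})$ are free semicircular families and the last is free from the tensor product. It corresponds to a mass $\gamma$ at the origin and atoms at the points $(\lambda_m,\lambda_m)$ with integer multiplicities. Theorem \ref{thm3} says that exactly three more things can happen. A multiplicity can be any element of $\mathbb J$, an atom can leave the diagonal, and an arbitrary symmetric measure can sit on the axes. The proof explains why: $\mc R$ is a factor, and an atom of multiplicity $\delta$ produces an $\mc R$-bimodule of index $\delta^2$.

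If $\nu$ is the mass $\delta$ at $(1,1)$, the even moments of $x_{11}$ are the meander polynomials of \cite{dgg} at $\delta$. Curran, Jones and Shlyakhtenko \cite{cjs} realized these for $\delta\in\mathbb J$ in a symmetric enveloping algebra; see also \cite{nica}. Our existence proof is a colored and weighted version of their construction.

Section \ref{sec:prelim} collects background and two lemmas on invariant sequences. Flag cubes are studied in Section \ref{sec:cubes}, where Theorem \ref{thm1} is proved. Section \ref{sec:arrays} contains the proof of Theorem \ref{thm2}, and Section \ref{sec:orth} that of Theorem \ref{thm3}. Section \ref{sec:conclusion} gives a central limit theorem and discusses the scope of the results.

\section{Notations and preliminaries}\label{sec:prelim}

\subsection{Free probability}
Subalgebras are unital and embeddings preserve the trace. We use the inner product $\langle a,b\rangle=\tau(b^*a)$. For $Q\subset D$, the symbol $E_Q$ denotes both the conditional expectation and the projection onto $L^2(Q)$, and $D\ominus Q=\{c\in D:E_Q(c)=0\}$.

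We write $*_QD$ for the free product of a sequence of copies $\rho_m(D)$, $m\in\N$, with amalgamation over $Q$. A \textit{reduced word} is a product $\rho_{m_1}(c_1)\cdots\rho_{m_n}(c_n)$ with $n\geq1$, $c_t\in D\ominus Q$ and $m_t\neq m_{t+1}$. Reduced words are annihilated by $E_Q$, and together with $Q$ they span a weakly dense $*$-subalgebra. Reduced words with different sequences $(m_t)$ are orthogonal.

For $\bi\in\N^k$, $\ker\bi$ is the partition of $\{1,\dots,k\}$ into the level sets of $\bi$. We put $\chi_\pi(\bi)=1$ if $\pi\leq\ker\bi$ and $\chi_\pi(\bi)=0$ otherwise. The functions $\chi_\pi$ are linearly independent on $[n]^k$ when $n\geq k$. For $\pi\in NC(k)$, the nested moments and free cumulants of a conditional expectation $E$ are denoted $E^{(\pi)}$ and $\kappa^{(\pi)}$. We use the moment-cumulant formula $E^{(\sigma)}=\sum_{\pi\leq\sigma}\kappa^{(\pi)}$ and the characterization of freeness by the vanishing of mixed cumulants \cite{sp}.

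\subsection{Free quantum groups}
Let $G$ be one of $S^+,H^+,B^+,O^+$. The algebra $C(G_n)$ is generated by the self-adjoint entries of an orthogonal matrix $(u_{ij})_{i,j\leq n}$, and $S_n\subset G_n\subset G_{n+1}$. The Haar state $h$ is a trace, and it is faithful on polynomials in the $u_{ij}$. Let $NC_G(k)$ consist of the noncrossing partitions whose block sizes all lie in $\Lambda(G)$. By \cite{bs}, a function $F:[n]^k\to\C$ satisfies
\begin{equation}\label{fixed}
\sum_{\bi\in[n]^k}F(\bi)\,u_{i_1j_1}\cdots u_{i_kj_k}=F(\bj)1\qquad(\bj\in[n]^k)
\end{equation}
if and only if it is a linear combination of the $\chi_\pi$ with $\pi\in NC_G(k)$.

\begin{definition}
Let $z$ be a family of self-adjoint elements, and let $y_i=(y_i^a)_a$, $i\in\N$, be a sequence of such families with a common set of labels $a$. The sequence is \textit{$G$-invariant over $z$}, or over $W^*(z)$, if \eqref{fixed} holds for all $n$ and all functions
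\[
F(\bi)=\tau(y_{i_1}^{a_1}p_1\cdots y_{i_k}^{a_k}p_k),\qquad p_1,\dots,p_k\in W^*(z).
\]
An array $(x_\bi)_{\bi\in\N^d}$ is \textit{$G$-invariant in its $k$-th index} if the sequence of slices $(x_\bi:i_k=m)$, $m\in\N$, is $G$-invariant over $\C$. It is \textit{separately $G$-invariant} if this holds for every $k$.
\end{definition}

Since $G_n\subset G_m$ for $m>n$, equation \eqref{fixed} then also holds with coefficients $p_t\in W^*(z,y_i:i>n)$. It follows that $G$-invariance over $z$ is equivalent to the existence, for every $n$, of an embedding $\alpha:D\to D\wot L^\infty(G_n)$, where $D=W^*(z,y_1,y_2,\dots)$, such that
\[
\alpha(y_j^a)=\sum_{i\leq n}y_i^a\otimes u_{ij}\quad(j\leq n),\qquad (\tau\otimes\id)\alpha=\tau(\cdot)1,
\]
and $\alpha(p)=p\otimes1$ for $p\in W^*(z,y_i:i>n)$.

\subsection{Invariant sequences}
The first lemma is a form of the de Finetti theorems of \cite{ks,cur1,cur2,bcs}. We include a short proof because we need it for families and over a prescribed subalgebra.

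\begin{lemma}\label{definetti}
Let $P$ be a subalgebra and put $P_S=W^*(P,y_i:i\in S)$ for $S\subset\N$. The following are equivalent:
\begin{enumerate}
\item $(y_i)$ is $G$-invariant over $P$, and $E_{P_T}(P_S)\subset P$ whenever $S\cap T=\emptyset$.
\item The $y_i$ are free and identically distributed over $P$, and the $P$-valued cumulants of $y_1$ vanish in all orders outside $\Lambda(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=E_P$ and $F(\bi)=E(y_{i_1}^{a_1}p_1\cdots y_{i_k}^{a_k}p_k)$. Invariance over $P$ means that each such $F$ has the form $\sum_{\pi\in NC(k)}c_\pi\chi_\pi$, with $c_\pi\in P$ and $c_\pi=0$ for $\pi\notin NC_G(k)$. Under (2) this holds with
\begin{equation}\label{cpi}
c_\pi=\kappa^{(\pi)}[y_1^{a_1}p_1,\dots,y_1^{a_k}p_k],
\end{equation}
and the second condition in (1) follows from freeness.

Assume (1). If $S\cap T=\emptyset$, $w\in P_S$ and $u,v\in P_T$, then $E(uwv)=E(uE(w)v)$. Let $\ker\bi=\sigma$ be noncrossing. Removing its interval blocks one at a time gives
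\[
\sum_{\pi\leq\sigma}c_\pi=F(\bi)=E^{(\sigma)}[y_1^{a_1}p_1,\dots,y_1^{a_k}p_k].
\]
M\"obius inversion on $NC(k)$ yields \eqref{cpi}. So the moments are those of a free identically distributed sequence. Taking for $\pi$ the partition with one block shows that the $k$-th cumulants vanish for $k\notin\Lambda(G)$.
\end{proof}

\begin{lemma}\label{persist}
Let $(y_i)$ be $G$-invariant over $z$, and let $D=W^*(z,y_1,y_2,\dots)$. Let $Q$ be generated by a subfamily of $z$ and by the $y_i^a$, where $i\in\N$ and $a$ runs over a fixed set of labels. Then in $*_QD$ the sequence of families $(\rho_m(y_i^a))_{m,a}$, $i\in\N$, is $G$-invariant over $(\rho_m(z))_m$.
\end{lemma}

\begin{proof}
Fix $n$ and let $\mc L=L^\infty(G_n)$. Clearly $\alpha(Q)\subset Q\wot\mc L$. Let $q_\bj$ be a monomial in the generators of $Q$, whose indices in $[n]$ are $j_1,\dots,j_k$ in this order. By orthogonality of $u$,
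\[
\sum_{\bj\in[n]^k}\alpha(q_\bj)(1\otimes u_{i_kj_k}\cdots u_{i_1j_1})=q_\bi\otimes1.
\]
Hence $\alpha(Q)(1\otimes\mc L)$ spans a dense subspace of $L^2(Q\wot\mc L)$. For $c\in D\ominus Q$, $q\in Q$ and $f\in\mc L$ we have $(\tau\otimes h)(\alpha(c)\alpha(q)(1\otimes f))=\tau(cq)h(f)=0$. Therefore $(E_Q\otimes\id)\alpha(c)=0$.

The embeddings $\beta_m=(\rho_m\otimes\id)\alpha$ agree on $Q$, and the algebras $\rho_m(D)\wot\mc L$ are free over $Q\wot\mc L$. So $E_Q\otimes\id$ annihilates $\beta_{m_1}(c_1)\cdots\beta_{m_r}(c_r)$ whenever $c_t\in D\ominus Q$ and $m_t\neq m_{t+1}$. Thus there is an embedding $\tilde\alpha$ of $*_QD$ into $(*_QD)\wot\mc L$ with $\tilde\alpha\rho_m=\beta_m$. The identity $(\tau\otimes\id)\tilde\alpha=\tau(\cdot)1$ holds on $Q$ and on reduced words, hence everywhere.
\end{proof}

\section{Flag cubes and their developments}\label{sec:cubes}

We will also use cubes $(D_I)_{I\subset V}$ on infinite sets $V$, with the same definitions. Two consequences of \eqref{flag} are needed. Taking $J=\emptyset$ gives $E_K(D_I)\subset D_{I\cap K}$, so that
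\begin{equation}\label{commute}
E_KE_I=E_{I\cap K}.
\end{equation}
Moreover, for $\eta\in L^2(D_K)$,
\begin{equation}\label{perp}
\eta\perp D_{I\cap K}D_{J\cap K}\quad\Longrightarrow\quad\eta\perp D_ID_J.
\end{equation}

\begin{example}
For $d=2$, condition \eqref{flag} is equivalent to \eqref{commute}. This fails for $d=3$. Let $\epsilon,\epsilon'$ be independent random signs, let $D_{\{1,2\}},D_{\{1,3\}},D_{\{2,3\}}$ be generated by $\epsilon,\epsilon',\epsilon\epsilon'$ respectively, and let $D_I=\C$ for $|I|\leq1$. Then \eqref{commute} holds, but $E_{\{2,3\}}(\epsilon\epsilon')\notin\C$. On the other hand, the cube $D_I=L^\infty(\xi_J:J\subset I)$ of the classical representation, with independent variables $\xi_J$, is flag.
\end{example}

\begin{definition}\label{development}
Let $(D_I)_{I\subset[d]}$ be a cube, and let $M$ be generated by the images of embeddings $\rho_\bi:D\to M$, $\bi\in\N^d$. For a $d$-tuple $\bS=(S_1,\dots,S_d)$ of possibly empty subsets of $\N$, set
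\[
M_\bS=\bigvee_{\bi\in\N^d}\rho_\bi\bigl(D_{\{k:\,i_k\in S_k\}}\bigr).
\]
We call $(M,(\rho_\bi))$ a \textit{free development} if the following hold:
\begin{enumerate}
\item[(D1)] The restriction of $\rho_\bi$ to $D_I$ depends only on $(i_k)_{k\in I}$.
\item[(D2)] $E_{M_\bS}E_{M_\bT}=E_{M_{\bS\cap\bT}}$, where intersections are taken coordinatewise.
\item[(D3)] For each $k$, the slices $M_{(\N,\dots,\{m\},\dots,\N)}$, $m\in\N$, are free over $M_{(\N,\dots,\emptyset,\dots,\N)}$. Here $\{m\}$ and $\emptyset$ are in position $k$.
\end{enumerate}
\end{definition}

We will build the development one direction at a time. The key point is that the flag condition survives each step.

Let $(D_I)_{I\subset V}$ be a cube and $k\in V$. Put $Q=D_{V\setminus\{k\}}$ and $M=*_QD$. Let $V'=(V\setminus\{k\})\sqcup\N$ be obtained by replacing $k$ by a new copy of $\N$. For $I\subset V'$ and $m\in\N$ define subsets of $V$ by
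\[
I_0=I\cap(V\setminus\{k\}),\qquad I_m=\begin{cases}I_0\cup\{k\},&m\in I,\\ I_0,&m\notin I.\end{cases}
\]
Note that $(I\cap K)_m=I_m\cap K_m$. The algebras $M_I=\bigvee_m\rho_m(D_{I_m})$ form a cube on $V'$, which we call the \textit{splitting at $k$}.

\begin{lemma}\label{splitting}
The splitting of a flag cube is flag.
\end{lemma}

\begin{proof}
Fix $K\subset V'$. By \eqref{commute}, $E_Q$ maps $D_{K_m}$ onto $D_{K_0}$. So $M_K$ is densely spanned by $D_{K_0}$ and the reduced words with letters in the spaces $\rho_m(D_{K_m}\ominus Q)$. Taking inner products with these elements gives two facts.
\begin{enumerate}
\item[(a)] $E_{M_K}\rho_m=\rho_mE_{K_m}$.
\item[(b)] If $\eta\in L^2(D)$ is orthogonal to $D_{K_m}Q$, and $u$ is a reduced word whose first letter is not in the $m$-th copy, then $\rho_m(\eta)u\perp M_K$.
\end{enumerate}
For (b), observe that $E_Q(y^*\eta)=0$ for all $y\in D_{K_m}$, including $y=1$. Hence the product of the adjoint of a spanning element with $\rho_m(\eta)u$ is again a reduced word, with one letter in $L^2$, and has trace zero.

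An \textit{$(I,J)$-word of length $n$} is a product $w=\rho_{m_1}(c_1)\cdots\rho_{m_n}(c_n)$ for which there is a position $r$ with
\[
c_t\in D_{I_{m_t}}\ (t<r),\qquad c_r\in D_{I_{m_r}}D_{J_{m_r}},\qquad c_t\in D_{J_{m_t}}\ (t>r).
\]
Let $W_n$ be the closed span of the $(I,J)$-words of length at most $n$. The union of the $W_n$ is dense in $[M_IM_J]$, and $D_{I_0}W_n\subset W_n$. We prove by induction on $n$, for all $I$ and $J$, that
\[
E_{M_K}(W_n)\subset\mc V:=[M_{I\cap K}M_{J\cap K}].
\]
For $n=1$ this follows from (a) and \eqref{flag}.

Let $w$ be a word of length $n\geq2$. If $m_t=m_{t+1}$ for some $t$, then $w\in W_{n-1}$, so assume this does not happen. Replacing $w$ by $w^*$ and exchanging $I$ and $J$ if necessary, we may also assume $r>1$. Put $m=m_1$, $c_t^\circ=c_t-E_Q(c_t)$, and consider the reduced word
\[
u=\rho_{m_2}(c_2^\circ)\cdots\rho_{m_n}(c_n^\circ).
\]
By \eqref{flag}, $E_Q(c_t)$ lies in $D_{I_0}$ for $t<r$, in $[D_{I_0}D_{J_0}]$ for $t=r$, and in $D_{J_0}$ for $t>r$. A letter from $D_{I_0}$, $D_{I_0}D_{J_0}$ or $D_{J_0}$ in the corresponding position can be absorbed into a neighbor, which shortens the word. Only the letter in position $r$ has to be approximated in $L^2$, and the others are bounded. Expanding $u$ therefore gives
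\[
u\in W_{n-1},\qquad w-\rho_m(c_1)u\in W_{n-1}.
\]

It remains to treat $\rho_m(c_1)u$. Write $c_1=\xi+\eta$, where $\xi\in[D_{I_m\cap K_m}D_{I_0}]$ and $\eta\in L^2(D_{I_m})$ is orthogonal to this space. By \eqref{perp}, $\eta\perp D_{K_m}Q$, so $E_{M_K}(\rho_m(\eta)u)=0$ by (b). For $y\in D_{I_m\cap K_m}$ and $q\in D_{I_0}$, the induction hypothesis gives
\[
E_{M_K}(\rho_m(yq)u)=\rho_m(y)E_{M_K}(qu)\in M_{I\cap K}\mc V\subset\mc V.
\]
Since $u$ is bounded, it follows that $E_{M_K}(\rho_m(\xi)u)\in\mc V$.
\end{proof}

\begin{proposition}\label{existence}
A flag cube $(D_I)_{I\subset[d]}$ has a unique free development. Suppose that $D_I=W^*(y_J:J\subset I)$, and that for some $k$ the $D_{\hat k}$-valued cumulants of $(y_I)_{I\ni k}$ vanish in all orders outside $\Lambda(G)$. Then the array $(\rho_\bi(y_{[d]}))$ is $G$-invariant in its $k$-th index.
\end{proposition}

\begin{proof}
\textit{Uniqueness.} We show by induction on $r$ that, for fixed $i_{r+1},\dots,i_d$, the cube determines the joint distribution of the embeddings $\rho_\bi$ with $(i_1,\dots,i_r)\in\N^r$. The case $r=0$ is trivial. For $r\geq1$ let
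\[
A_S=M_{(\N,\dots,\N,S,\{i_{r+1}\},\dots,\{i_d\})}.
\]
By (D2) and (D3), the algebras $A_{\{m\}}$ are free over $A_\emptyset$. The algebra $A_{\{m\}}$ is generated by the embeddings with $i_r=m$, whose joint distribution is known by induction. Its subalgebra $A_\emptyset$ is generated by their restrictions to $D_{\hat r}$, which do not depend on $m$. Freeness with amalgamation now determines the joint distribution.

\textit{Existence.} Split the cube successively at each of $1,\dots,d$, in any order, and let $\rho_\bi$ be the composite embeddings. The result is a cube on the disjoint union of $d$ copies of $\N$, whose algebras are the $M_\bS$. It is flag by Lemma \ref{splitting}, so (D2) holds. Property (D1) holds by construction.

For (D3), choose generating families $y_I$ as in the statement; one may always take all self-adjoint elements of $D_I$. Fix $k$. At any stage after the splitting at $k$, with $\bi$ running over the indices introduced so far, consider the families
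\[
\tilde y_m=(\rho_\bi(y_I):k\in I,\ i_k=m),\qquad z=(\rho_\bi(y_I):k\notin I).
\]
Immediately after the splitting at $k$, the $\tilde y_m$ are free and identically distributed over $W^*(z)$. By Lemma \ref{definetti} they are $S^+$-invariant over $z$. A later splitting at $l$ amalgamates over the algebra generated by the $\rho_\bi(y_I)$ with $l\notin I$, so it preserves this invariance by Lemma \ref{persist}. At the end, invariance, (D2) and Lemma \ref{definetti} give (D3).

\textit{Invariance.} By uniqueness we may split at $k$ first. Under the cumulant hypothesis, the $\tilde y_m$ are then $G$-invariant over $z$ after the first step. They remain so by Lemma \ref{persist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
It remains to show that a cube with a free development is flag. By (D2), \eqref{commute} holds, so $E_K$ is the product of the $E_{\hat k}$ with $k\notin K$. It therefore suffices to check \eqref{flag} for $K=\hat k$.

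Put $Q=D_{\hat k}$, and let $\rho_m$ be the embedding with $i_k=m$ and all other indices equal to $1$. By (D2) and (D3) the $\rho_m(D)$ are free over $Q$. Let $a\in D_I$ and $b\in D_J$. If $k\notin I\cap J$, then $E_Q(ab)\in D_{I\setminus\{k\}}D_{J\setminus\{k\}}$ by \eqref{commute}. So suppose $k\in I\cap J$.

Write $a=\xi+\eta$, where $\xi\in[D_{I\setminus\{k\}}D_{I\cap J}]$ and $\eta\in L^2(D_I)$ is orthogonal to this space. By \eqref{commute}, $E_Q(\xi b)\in[D_{I\setminus\{k\}}D_{J\setminus\{k\}}]$. We claim that $E_Q(\eta b)=0$. Let $N_I=\bigvee_m\rho_m(D_I)$, which is one of the algebras $M_\bS$. Then
\[
\|E_Q(\eta b)\|_2^2=\langle\rho_2(\eta b),\rho_1(\eta b)\rangle=\langle\rho_2(\eta)v,\rho_1(\eta)\rangle,\qquad v=E_{N_I}\bigl(\rho_2(b)\rho_1(b)^*\bigr),
\]
and $v\in N_{I\cap J}$ by (D2). The choice of $\eta$ gives $E_Q(\eta y)=0$ for all $y\in D_{I\cap J}$. Hence $\rho_2(\eta)N_{I\cap J}$ lies in the closed span of the reduced words beginning in the second copy. These are orthogonal to $\rho_1(\eta)$, which proves the claim.
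\end{proof}

\section{Separately invariant arrays}\label{sec:arrays}

We now extract a flag cube from an invariant array. As in Aldous's proof of the classical theorem \cite{ald}, the idea is to condition on an infinite reservoir of negative indices.

\begin{proof}[Proof of Theorem \ref{thm2}]
The implication (2)$\Rightarrow$(1) is contained in Proposition \ref{existence}.

Assume (1), and let $M$ be generated by the entries. Since $S_n\subset G_n^{(k)}$, finite permutations of each index act on $M$ by trace-preserving automorphisms. Relabel each index by a bijection $\N\to\Z$. The part of the new array indexed by $\N^d$ has the same distribution as $X$. For a $d$-tuple $\bS$ of subsets of $\N$, define
\[
M_\bS=W^*\bigl(x_\bj:\ j_k\in S_k\text{ or }j_k\leq0,\text{ for each }k\bigr).
\]
We claim that
\begin{equation}\label{bigflag}
E_{M_\bU}(M_\bS M_\bT)\subset[M_{\bS\cap\bU}M_{\bT\cap\bU}].
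\end{equation}
Let $a$ and $b$ be monomials in the generators of $M_\bS$ and $M_\bT$. Let $\theta_n$ be the automorphism which, in each direction $k$, exchanges $i$ and $-n-i$ for every positive index $i\notin U_k$ occurring in position $k$ in $a$ or $b$. For large $n$ we have $\theta_n(a)\in M_{\bS\cap\bU}$ and $\theta_n(b)\in M_{\bT\cap\bU}$. Any given monomial $v$ in the generators of $M_\bU$ is fixed by $\theta_n$ for large $n$, and then $\tau(v\,\theta_n(ab))=\tau(vab)$. So the bounded sequence $\theta_n(a)\theta_n(b)$ converges weakly in $L^2$ to $E_{M_\bU}(ab)$. This proves \eqref{bigflag}.

For $I\subset[d]$ let $y_I$ be the family of entries $x_\bj$ with $j_k=1$ for $k\in I$ and $j_k\leq0$ for $k\notin I$. Let $D_I=W^*(y_J:J\subset I)$. This is $M_\bS$ with $S_k=\{1\}$ for $k\in I$ and $S_k=\emptyset$ otherwise, so the cube is flag by \eqref{bigflag}. For $\bi\in\N^d$, let $\rho_\bi$ be the restriction to $D$ of the automorphism which exchanges $1$ and $i_k$ in each direction $k$. Then $\rho_\bi(y_{[d]})=x_\bi$, property (D1) holds, and the $M_\bS$ are the algebras of Definition \ref{development}. Property (D2) follows from \eqref{bigflag}.

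Fix $k$ and let $P=W^*(x_\bj:j_k\leq0)$. The slices $(x_\bj:j_k=m)$, $m\geq1$, are $G^{(k)}$-invariant over $P$. By (D2) and Lemma \ref{definetti} they are free over $P$, which is (D3), and their cumulants vanish in orders outside $\Lambda(G^{(k)})$. The first slice contains $(y_I)_{I\ni k}$, and $E_P$ restricts to $E_{\hat k}$ on $D$ by (D2). This gives the cumulant condition in (2).

For $S^+$ the cumulant condition is empty, and one can take all self-adjoint elements of $D_I$ for $y_I$. This gives the last assertion.
\end{proof}

\begin{example}
Let $d=2$, $D_\emptyset=\C$, $D_{\{1\}}=A$ and $D_{\{2\}}=B$. If $A=B=\C$, we obtain the matrices with free identically distributed entries. If $D=A\wot B$, the development is $(*_\C A)\wot(*_\C B)$, which contains the matrices $a_i\otimes b_j$ of \cite{cs}. If $D=A*B$, it is $(*_\C A)*(*_\C B)$, which contains the matrices $a_ib_j+b_ja_i$ built from two mutually free sequences. In general, take for $x$ all self-adjoint elements of $D$. Then the commuting square can be recovered from the distribution of the matrix, since for instance $D_{\{1\}}=\{c:\rho_{(1,1)}(c)=\rho_{(1,2)}(c)\}$.
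\end{example}

\section{The free orthogonal case}\label{sec:orth}

In Sections \ref{sec:tails}--\ref{sec:loops}, $X=(x_{ij})$ is a separately $S^+$-invariant matrix with self-adjoint entries, and $M=W^*(x_{ij})$. Rotations will only be used in Section \ref{sec:proof3}. We use repeatedly that if the inner products $\langle v_m,v_{m'}\rangle$ of a sequence of vectors depend only on whether $m=m'$, then the averages $\frac1n\sum_{m\leq n}v_m$ converge in norm.

\subsection{The tail algebras}\label{sec:tails}

\begin{lemma}\label{tails}
Let $w$ be a polynomial in the entries and in elements of $\mc R$. Let $w_1,w_2,\dots$ be obtained by moving its column indices into pairwise disjoint sets. Then $\frac1n\sum_{m\leq n}w_m\to E_{\mc R}(w)$ in $L^2$. The vectors fixed by all finite column permutations are those of $L^2(\mc R)$, and the columns are free and identically distributed over $\mc R$. The same holds for the rows and $\mc C$.
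\end{lemma}

\begin{proof}
Column permutations fix $\mc R$ pointwise. The averages converge, and their limit $w_\infty$ lies in $\mc R$. Let $v$ be either a column-invariant vector, or a polynomial in $\mc R$ and in columns not occurring in $w$. Then $\langle w_m,v\rangle=\langle w,v\rangle$ for large $m$, so $\langle w_\infty,v\rangle=\langle w,v\rangle$. The first case shows that $w_\infty=E_{\mc R}(w)$, and that an invariant vector orthogonal to $\mc R$ is zero. The second case gives the condition on expectations in Lemma \ref{definetti}(1). The columns are $S^+$-invariant over $\mc R$, since $\mc R\subset W^*(x_{ij}:j>n)$ for all $n$. So that lemma applies.
\end{proof}

From now until the end of Section \ref{sec:loops}, assume that $X$ has independent tails. Then $E_{\mc C}=\tau$ on $\mc R$.

\begin{lemma}\label{factor}
If $\mc R\neq\C$, then $\mc R'\cap M=\mc C$. In any case $\mc R$ is a factor.
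\end{lemma}

\begin{proof}
If $\mc R\neq\C$, there is a polynomial $w$ in the entries with $r=E_{\mc R}(w)-\tau(w)\neq0$. By Lemma \ref{tails}, $r$ lies in the algebra generated by finitely many rows. Let $z\in\mc R'\cap M$ with $E_{\mc C}(z)=0$. Choose a polynomial $p$ such that $z_0=p-E_{\mc C}(p)$ satisfies $\|z-z_0\|_2<\varepsilon$. Permute the rows of $r$ so that they avoid those of $p$. Freeness of the rows over $\mc C$ gives $z_0r\perp rz_0$ and $\|z_0r\|_2=\|z_0\|_2\|r\|_2$. Hence
\[
\|z_0\|_2\|r\|_2\leq\|z_0r-rz_0\|_2\leq2\varepsilon\|r\|.
\]
Letting $\varepsilon\to0$ gives $z=0$. So $\mc R'\cap M=\mc C$, and the center of $\mc R$ lies in $\mc R\cap\mc C=\C$.
\end{proof}

\subsection{The spectral measure}\label{sec:spectral}
We recall some facts from \cite{jon,js}. Write $E=E_{\mc R}$, let $e$ be the corresponding projection on $L^2(M)$, and let $J$ be the conjugation $a\mapsto a^*$. The basic construction $\mc N=\langle M,e\rangle$ is the commutant of the right action of $\mc R$. It has a faithful normal semifinite trace with $\Tr(aeb)=\tau(ab)$ for $a,b\in M$, and $\Tr(eTe)=\langle T1,1\rangle$ for $T\in\mc N$. For a projection $p\in\mc N$, $\Tr(p)$ is the dimension of $pL^2(M)$ as a right $\mc R$-module. By Jones's theorem, if a nonzero bimodule over a finite factor has finite left and right dimensions, then their product is the square of an element of $\mathbb J$.

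Put $\xi_k=x_{k1}$ and
\[
\Theta_n=\frac1n\sum_{k\leq n}\xi_ke\xi_k\in\mc N.
\]
These operators are positive and bounded by $\|x_{11}\|^2$. By row exchangeability they converge in $L^2(\mc N,\Tr)$, and hence strongly, to a positive operator $\Theta\in\mc N$ with $\Tr(\Theta^2)<\infty$. Let $\Theta'=J\Theta J$.

Both $\Theta$ and $\Theta'$ map $M$ into $M$, because $\|\Theta_n(a)\|\leq\|x_{11}\|^2\|a\|$. Both commute with the unitaries of $L^2(M)$ given by finite row permutations. So on the von Neumann algebra $\mc E$ generated by $\Theta$ and $\Theta'$, the functional $\phi(T)=\langle T\xi_k,\xi_k\rangle$ does not depend on $k$.

\begin{lemma}\label{theta}
The operators $\Theta$ and $\Theta'$ are $\mc R$-bimodule maps, and they commute. Moreover,
\begin{equation}\label{trace}
\Tr(\Theta T)=\phi(T)\qquad\text{for }T\in\mc E\text{ with }\Tr(T^*T)<\infty.
\end{equation}
\end{lemma}

\begin{proof}
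For $b$ in the algebra generated by $\mc R$ and the first column, let $\tilde b$ be its copy in the second column. For $a,b,c,d$ in this algebra, freeness of the columns gives
\[
\Tr((aeb)^*ced)=\tau(E(a^*c)E(db^*))=\tau((a\tilde b)^*c\tilde d).
\]
So $aeb\mapsto a\tilde b$ extends to an isometric $\mc R$-bimodule map from a subspace of $L^2(\mc N,\Tr)$ into $L^2(M)$. It sends $\Theta_n$ to $\frac1n\sum_kx_{k1}x_{k2}$, and hence sends $\Theta$ to $E_{\mc C}(x_{11}x_{12})$. This element commutes with $\mc R$, so $\Theta$ commutes with the left action of $\mc R$. It commutes with the right action because it lies in $\mc N$. Thus $\Theta$ and $\Theta'$ are bimodule maps, and $\mc E\subset\mc N$.

For $T\in\mc E$ we have $\Tr(\Theta_nT)=\frac1n\sum_k\Tr(e\xi_kT\xi_ke)=\phi(T)$. Letting $n\to\infty$ gives \eqref{trace}. Consequently, for $S,T\in\mc E$,
\[
\phi(S\Theta T)=\Tr(\Theta S\Theta T)=\Tr(\Theta T\Theta S)=\phi(T\Theta S).
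\]
With $S=\Theta'$ and $T=\Theta\Theta'$ this reads $\phi(\Theta'\Theta\Theta\Theta')=\phi(\Theta\Theta'\Theta\Theta')$. Since $\phi(JTJ)=\overline{\phi(T)}$, we also have $\phi(\Theta\Theta'\Theta'\Theta)=\phi(\Theta'\Theta\Theta'\Theta)$. Adding these identities gives $\phi(C^*C)=0$ for $C=\Theta\Theta'-\Theta'\Theta$. So $C$ vanishes on the closed bimodule generated by the $\xi_k$. That bimodule contains the ranges of the self-adjoint operators $\Theta$ and $\Theta'$, so both vanish on its complement. Hence $C=0$.
\end{proof}

Let $\nu$ be the joint spectral measure defined by $\int f\,d\nu=\phi(f(\Theta,\Theta'))$. Write $\check f(s,t)=f(t,s)$. For real $f$ we have $Jf(\Theta,\Theta')J=\check f(\Theta,\Theta')$, so $\nu$ is symmetric.

\begin{proposition}\label{admissible}
The measure $\nu$ is admissible.
\end{proposition}

\begin{proof}
Clearly $\nu$ is finite and compactly supported. Let $F\subset[\varepsilon,\infty)^2$ be a Borel set with $\nu(F)>0$, and let $p=1_F(\Theta,\Theta')$. Then $pL^2(M)$ is a nonzero bimodule over the factor $\mc R$. The operator $T=(s^{-1}1_F)(\Theta,\Theta')$ satisfies $T^*T\leq\varepsilon^{-4}\Theta^2$ and $\Theta T=p$. By \eqref{trace}, the right dimension of the bimodule is $\Tr(p)=\int_Fs^{-1}\,d\nu$. In the same way its left dimension is $\Tr(JpJ)=\int_Ft^{-1}\,d\nu$. By Jones's theorem,
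\[
\Bigl(\int_Fs^{-1}\,d\nu\int_Ft^{-1}\,d\nu\Bigr)^{1/2}\in\mathbb J.
\]
Every element of $\mathbb J$ is at least $1$, so $\nu(F)\geq\varepsilon$. Hence the restriction of $\nu$ to $[\varepsilon,\infty)^2$ is a finite sum of atoms. Taking for $F$ a single atom gives $\delta(s,t)\in\mathbb J$.
\end{proof}

\subsection{Evaluation of meandric systems}\label{sec:loops}

\begin{proposition}\label{loops}
If $\ker\bi=\pi$ and $\ker\bj=\sigma$ lie in $NC_2(2k)$, then
\[
\tau(x_{i_1j_1}\cdots x_{i_{2k}j_{2k}})=w_\nu(\pi,\sigma).
\]
\end{proposition}

\begin{proof}
For a monomial $f=s^pt^q$ put $\xi_i[f]=f(\Theta,\Theta')\xi_i\in M$, so that $\xi_i[f]^*=\xi_i[\check f]$. For monomials $f,g,h$ and $r\in\mc R$ we have the following limits in $L^2$:
\begin{align}
\frac1n\sum_{m\leq n}E(\xi_m[f]\,\xi_m[g])&\longrightarrow\Bigl(\int f\check g\,d\nu\Bigr)1,\label{circle}\\
\frac1n\sum_{m\leq n}\xi_m[f]\,E\bigl(\xi_m[g]\,r\,\xi_i[h]\bigr)&\longrightarrow r\,\xi_i[sf\check gh].\label{zigzag}
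\end{align}
Indeed, the limit in \eqref{circle} exists and is a row-invariant vector of $L^2(\mc R)$. It is therefore the scalar $\tau(\xi_1[f]\xi_1[g])=\int f\check g\,d\nu$. For \eqref{zigzag}, note that a self-adjoint right $\mc R$-linear operator $T$ preserving $M$ satisfies $E((Ta)^*b)=E(a^*T(b))$. So the left side equals $f(\Theta,\Theta')\,\Theta_n\,\check g(\Theta,\Theta')(r\xi_i[h])$, and Lemma \ref{theta} gives the limit.

By freeness of the columns, the moment in the statement equals $\tau(E^{(\sigma)}[\xi_{i_1},\dots,\xi_{i_{2k}}])$. We prove by induction on $k$ that, more generally, for monomials $f_1,\dots,f_{2k}$,
\begin{equation}\label{decorated}
\tau\Bigl(E^{(\sigma)}\bigl[\xi_{i_1}[f_1],\dots,\xi_{i_{2k}}[f_{2k}]\bigr]\Bigr)=\prod_\ell\int s^{(\ell_+-1)/2}t^{(\ell_--1)/2}\prod_{v\in\ell}f_v^{\ell}\;d\nu.
\end{equation}
Here $f_v^\ell=f_v$ if the oriented loop $\ell$ crosses the line upward at $v$, and $f_v^\ell=\check f_v$ otherwise. Reversing a loop exchanges $s$ and $t$ in its integrand, so the right side does not depend on the orientations.

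Choose a block $\{v,v+1\}$ of $\pi$. The left side of \eqref{decorated} is unchanged if the index $i_v=i_{v+1}$ is replaced by any $m$ not occurring elsewhere. We may therefore average over $m\leq n$ and let $n\to\infty$. Let $u$ and $w$ be the $\sigma$-partners of $v$ and $v+1$. There are three cases.

\textit{Case 1: $w=v$.} The points $v,v+1$ form a loop with $\ell_+=\ell_-=1$. By \eqref{circle} this loop can be removed at the cost of the factor $\int f_v\check f_{v+1}\,d\nu$, as required.

\textit{Case 2: $w>v+1$.} Then $u<v$ or $u>w$. Let $r\in\mc R$ be the nested expectation of the terms strictly between $v+1$ and $w$. The left side contains the factor
\[
\xi_m[f_v]\,E\bigl(\xi_m[f_{v+1}]\,r\,\xi_{i_w}[f_w]\bigr).
\]
When $u<v$, this is seen by moving the displayed expectation inside the one belonging to $\{u,v\}$. By \eqref{zigzag}, averaging replaces this factor by $r\,\xi_{i_w}[sf_v\check f_{v+1}f_w]$. We obtain the left side of \eqref{decorated} for a smaller system: the points $v,v+1$ are deleted, $\{u,w\}$ is a lower arc, and $f_w$ is replaced by $sf_v\check f_{v+1}f_w$.

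To compare the right sides, orient the original loop as $u\to v\to v+1\to w$. It crosses upward at $v$, downward at $v+1$ and upward at $w$. The new arc $u\to w$ has the same direction as $u\to v$, and two rightward arcs have disappeared. The new monomial at $w$ compensates exactly for these changes. So the right side is unchanged, and induction applies.

\textit{Case 3: $w<v$.} Then $w<u<v$. Taking adjoints reflects the system and replaces each monomial $f$ by $\check f$. This conjugates the left side of \eqref{decorated} and preserves the right side, which is real. The reflected system falls under Case 2.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{construct}
For every admissible $\nu$ there is a matrix with self-adjoint entries, in a tracial von Neumann algebra, whose moments are given by \eqref{moments}.
\end{proposition}

\begin{proof}
We adapt the diagrammatic construction of \cite{cjs}. For $\delta\in\mathbb J$, the Temperley--Lieb diagrams with loop value $\delta$, modulo the null vectors of the Markov trace, form a spherical C$^*$-tensor category with simple unit \cite{jon,jon2}. Its generating object $Y$ has a cup $R:1\to Y\otimes Y$ with $R^*R=\delta$ and $(R^*\otimes1)(1\otimes R)=1$.

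Suppose first that $\nu$ has finite support $Z\subset(0,\infty)^2$. For $z=(s,t)$ write $\check z=(t,s)$. Take the tensor product of one such category for each orbit $\{z,\check z\}$, with loop value $\delta(z)$ and generating object $Y_z=Y_{\check z}$, and adjoin direct sums. Let $Y=\bigoplus_{z\in Z}Y_z$, and let $R:1\to Y\otimes Y$ be the sum of the cups $1\to Y_z\otimes Y_{\check z}$. A function $f$ on $Z$ acts on $Y$ by the scalar $f(z)$ on $Y_z$. Then $(1\otimes f)R=(\check f\otimes1)R$, and a closed loop carrying $f$ has the value $\sum_z\delta(z)f(z)$.

Let $K_{p,q}=\Hom(Y^{\otimes q},Y^{\otimes p})$, drawn with $p$ legs at the top and $q$ at the bottom. It is a Hilbert space under the categorical trace. By sphericality, bending the leftmost top leg down is a unitary $K_{p,q}\to K_{p-1,q+1}$. For $T\in K_{p,q}$ define
\[
AT=(st)^{1/4}\otimes T\in K_{p+1,q+1},\qquad BT=(R^*\otimes1)(s^{1/2}\otimes T)\in K_{p-1,q+1},
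\]
with $BT=0$ if $p=0$. On $K=\bigoplus K_{p,q}$ we have $\|A\|^2=\nu(Z)$ and $\|B\|^2\leq\max_Zs$. Each of $A,B,B^*,A^*$ adds a vertical strand to the left of the diagram:
\begin{itemize}
\item for $A$, it carries $(st)^{1/4}$ and both its ends stay open;
\item for $B$, it carries $s^{1/2}$ and is joined to the leftmost top leg;
\item for $B^*$, it carries $t^{1/2}$ and is joined to the leftmost bottom leg;
\item for $A^*$, it carries $(st)^{1/4}$ and is joined to both of these legs.
\end{itemize}

Let $\mc F$ be the full Fock space over $\ell^2(\N)$, with vacuum $\Omega$ and creation operators $L_i$. On $\mc F\otimes\mc F\otimes K$ set
\[
x_{ij}=L_i\otimes L_j\otimes A+L_i^*\otimes L_j\otimes B+L_i\otimes L_j^*\otimes B^*+L_i^*\otimes L_j^*\otimes A^*.
\]
Expand a moment in the state given by $\Omega\otimes\Omega\otimes1$, where $1\in K_{0,0}$. The two Fock factors select exactly the terms indexed by noncrossing pairings $\pi\leq\ker\bi$ and $\sigma\leq\ker\bj$. The third factor is the value of the meandric system $(\pi,\sigma)$ with the above functions on its vertical strands.

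Orient a loop $\ell$ and slide all its functions onto one upward strand. This applies $f\mapsto\check f$ to the functions on downward strands. A point between two rightward arcs then contributes $s^{1/2}$, a point between two leftward arcs contributes $t^{1/2}$, and every other point contributes $(st)^{1/4}$. So the loop has the value
\[
\sum_{z=(s,t)}\delta(z)\,s^{\ell_+/2}t^{\ell_-/2}=\int s^{(\ell_+-1)/2}t^{(\ell_--1)/2}\,d\nu,
\]
and \eqref{moments} holds. Also $\|x_{ij}\|\leq2\nu(Z)^{1/2}+2\max_Zs^{1/2}$.

A general admissible $\nu$ is a weak limit of measures of this kind, with supports in a fixed compact set. To see this, keep the finitely many atoms in $[1/n,\infty)^2$. Approximate the part of $\nu$ on the axes by finitely many symmetric pairs of atoms at $(s,0)$ and $(0,s)$ with $s>0$. Move these to $(s,\varepsilon)$ and $(\varepsilon,s)$, with $\varepsilon<1/n$ so small that their multiplicities exceed $2$. The moments \eqref{moments} converge, and the norm bounds are uniform. So \eqref{moments} defines a state on the algebra of noncommutative polynomials, and the $x_{ij}$ are bounded in its GNS representation.

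Finally, this state is a trace. Move the last point of a meandric system to the front. This preserves the noncrossing property, and it reverses the directions of the two arcs at that point, of which one was rightward and one leftward. So all the numbers $\ell_\pm$ are unchanged. The vector state on the von Neumann algebra generated in the GNS representation is therefore a faithful normal trace.
\end{proof}

\subsection{Completion of the proof}\label{sec:proof3}

\begin{proof}[Proof of Theorem \ref{thm3}]
Assume (1). By \eqref{fixed}, applied to rows and to columns, the $k$-th moments have the form $\sum c(\pi,\sigma)\chi_\pi(\bi)\chi_\sigma(\bj)$ with $\pi,\sigma\in NC_2(k)$. In particular $X$ is separately $S^+$-invariant. Choosing $\ker\bi=\pi$ and $\ker\bj=\sigma$, Proposition \ref{loops} gives $c(\pi,\sigma)=w_\nu(\pi,\sigma)$. The measure $\nu$ is admissible by Proposition \ref{admissible}.

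Assume (2). Separate $O^+$-invariance follows from \eqref{fixed}. Let $u,v,w$ be monomials in the entries. Let $v'$ be a copy of $v$ with its columns moved, and $w'$ a copy of $w$ with its rows moved. Suppose that the columns of $v'$, and the rows of $w'$, occur nowhere else in $v'w'u$.

In every term of \eqref{moments} for $v'w'u$, the positions of $v'$ are paired among themselves by $\sigma$, and those of $w'$ are paired among themselves by $\pi$. Hence exchanging these two adjacent intervals keeps both pairings noncrossing. No arc joins the two intervals, so no arc changes its direction. It follows that $\tau(v'w'u)=\tau(w'v'u)$. For $u=1$ the sum factorizes, giving $\tau(v'w')=\tau(v)\tau(w)$. Averaging over $v'$ and $w'$ as in Lemma \ref{tails}, we see that $E_{\mc R}(v)$ and $E_{\mc C}(w)$ commute, and that their product has trace $\tau(v)\tau(w)$. So the tails are independent.

Every admissible measure occurs by Proposition \ref{construct}. For uniqueness, start with the loop on two points and apply the reductions of Cases 2 and 3 in reverse. For any $p,q\geq0$ this produces a single loop with $\ell_+=2p+1$ and $\ell_-=2q+1$. So the distribution of $X$ determines all the moments $\int s^pt^q\,d\nu$, and hence the compactly supported measure $\nu$.
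\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Propositions \ref{admissible} and \ref{loops} use only quantum permutations. So every separately quantum exchangeable matrix with independent tails has a spectral measure with multiplicities in $\mathbb J$. This measure governs the fluctuations of the matrix, much as the singular values of a kernel govern degenerate $U$-statistics.

\begin{proposition}
Let $X$ be a separately $S^+$-invariant matrix with self-adjoint entries, independent tails and spectral measure $\nu$. Suppose that $E_{\mc R}(x_{11})=E_{\mc C}(x_{11})=0$. Then for every $k$,
\[
\lim_{n\to\infty}\tau\Bigl(\Bigl(\frac1n\sum_{i,j\leq n}x_{ij}\Bigr)^k\Bigr)=\sum_{\pi,\sigma\in NC_2(k)}w_\nu(\pi,\sigma).
\]
\end{proposition}

\begin{proof}
The moment $\tau(x_{i_1j_1}\cdots x_{i_kj_k})$ depends only on $\pi=\ker\bi$ and $\sigma=\ker\bj$. The entries are centered, and the rows and columns are free over their tails. So the moment vanishes if $\pi$ or $\sigma$ has a singleton or is a crossing pairing. A pair $(\pi,\sigma)$ occurs with weight asymptotic to $n^{|\pi|+|\sigma|-k}$. Only pairs of noncrossing pairings survive in the limit, and Proposition \ref{loops} evaluates them.
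\end{proof}

Independence of the tails is a real restriction in the noncommutative setting. If $(a_i)$ and $(b_j)$ together form a free semicircular family, then $x_{ij}=a_ib_j+b_ja_i$ is separately $O^+$-invariant, but $a_1a_2\in\mc R$ and $b_1b_2\in\mc C$ do not commute. Such matrices are covered by Theorem \ref{thm2}, and we do not have a list of numerical parameters for them.

Unlike \cite{cs}, we have assumed that the state is a trace. This is used in the construction of developments, and again in Lemma \ref{theta}, where it provides the second operator $\Theta'$ and makes it commute with $\Theta$. We have also not addressed the problem in \cite{cs} of describing matrices invariant under conjugation by $S_n^+$, which concerns a different symmetry.

Finally, it would be interesting to have an explicit form of Theorem \ref{thm2} for three indices, under a suitable independence assumption. The moments of a separately $O^+$-invariant array of dimension three are indexed by triples of noncrossing pairings, that is, by trivalent graphs drawn in a book with three pages. Do unitary braided tensor categories play the role there that the Jones index plays for matrices?

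\end{document}
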